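# Diffusion at arbitrary disorder for random walks in partially random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk in a uniformly elliptic i.i.d. environment in which $m$ coordinates perform simple random walk. Bolthausen, Sznitman and Zeitouni proved an invariance principle for $m\ge13$, and for $m\ge7$ under a symmetry assumption. We prove the quenched invariance principle for all $m\ge3$, and for $m=2$ in $\mathbb Z^3$. No smallness, symmetry or ballisticity is assumed. In particular, a walk with an i.i.d. drift along one axis is diffusive in every dimension $d\ge3$. The three-dimensional proof uses a time-dependent form of Conlon's duality between the drifts $b$ and $-b$.

## 1. Introduction

A central conjecture on random walks in uniformly elliptic i.i.d. environments is that they are diffusive in dimension $d\ge3$, however strong the disorder. We prove this for a class of walks that are in general neither reversible nor balanced, and may have zero speed.

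Write $\mathbb Z^d=\mathbb Z^{d_0}\times\mathbb Z^m$ with $d_0\ge1$, and write sites as $z=(x,y)$. Let $\omega(z,\cdot)$, $z\in\mathbb Z^d$, be i.i.d. probability vectors on the $2d$ unit steps. Assume that, for constants $\kappa,q>0$,

$$\omega(z,e)\ge\kappa\ \text{ for all }e,\qquad \omega(z,e)=q\ \text{ for all unit steps }e\in\{0\}\times\mathbb Z^m .$$

The walk $Z_n=(X_n,Y_n)$ jumps from $z$ to $z+e$ with probability $\omega(z,e)$. Its quenched law from $z$ is $P^z_\omega$. We write $P$ for the joint law of $\omega$ and the walk from $0$.

**Theorem.** *Suppose that either*

*(I) $m\ge3$, or*

*(II) $m=2$ and $d_0=1$.*

*There are a deterministic $v\in\mathbb R^{d_0}$ and a deterministic positive definite matrix $\Sigma$ with the following property. For almost every $\omega$, under $P^0_\omega$, the linearly interpolated process*

$$n^{-1/2}\big(X_{nt}-ntv,\;Y_{nt}\big)_{t\ge0}$$

*converges in law to a Brownian motion with covariance $\Sigma\oplus2qI_m$. The walk is almost surely transient.*

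**Corollary.** *Let $d\ge3$ and let $b(z)$ be i.i.d. with $\|b\|_\infty<1/(2d)$. The walk that steps by $\pm e_1$ with probability $1/(2d)\pm b(z)$, and in each other direction with probability $1/(2d)$, satisfies a nondegenerate quenched invariance principle.*

The corollary is false for $d=1$, by Sinai's theorem [19]. We do not treat $m\le1$, or $m=2$ with $d_0\ge2$.

### Previous results

Bolthausen, Sznitman and Zeitouni [5] introduced this class, also allowing unequal weights for the free coordinates. They proved a law of large numbers for $m\ge5$. Their invariance principle needs $m\ge7$ with antipodal symmetry, or $m\ge13$ without it. Del Tenno [8] obtained the same thresholds for diffusions, and Holmes and Sun [11] extended the law of large numbers. These proofs use cut times of the two-sided walk $Y$, which do not exist for $m\le4$.

In low dimensions, invariance principles are known in three other regimes:

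- balanced environments [12];
- walks satisfying ballisticity conditions [2, 17, 20];
- small disorder with symmetry, by Bricmont and Kupiainen [6], Sznitman and Zeitouni [21], and Baur [1]. Baur's theorem covers the corollary for small, symmetrically distributed $b$.

Recent preprints [16] prove the directional zero–one law and that directional transience implies ballisticity. These statements do not concern fluctuations at zero speed.

To my knowledge, at arbitrary disorder the theorem is new for $m\le12$, and for $m\le6$ even with symmetry. The corollary was known for $d\ge14$, or $d\ge8$ with symmetry.

### Method

Conlon [7] studies periodic, reflection-invariant drifts along one axis. His key observation [7, §4] is that the axial differences $\psi(j+1)-\psi(j-1)$ of a harmonic function for $b$ solve the equations of the invariant measure for $-b$. The effective diffusivity is then a pairing of two positive densities, one for $b$ and one for $-b$.

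We use this structure to bound the influence of a box of the environment. That influence is an occupation probability times the oscillation of a space-time harmonic function. By duality, both factors are controlled by one regularity estimate for monotone functions, applied once to $-b$ and once to $b$.

Section 3 gives a criterion for diffusivity. Section 4 verifies it in case (I), where duality is not needed. Sections 5 and 6 treat case (II).

**Conventions.** Constants $c,C>0$ may depend on the law of $\omega$ and on the exponent $p$ below. A *dyadic* number is a power of two. We use the following standard estimates [14]:

- $P(Y_n=y)\le Cn^{-m/2}$ and $P(Y_n=0)\ge cn^{-m/2}$.
- The laws of $Y_n$ from $y$ and from $y'$ have total variation distance at most $C|y-y'|/\sqrt n$.
- Simple random walk in $\mathbb Z^3$ hits $y$ with probability at most $C/|y|$. It visits a given ball of radius $\rho\ge1$ after time $n$ with probability at most $C\rho/\sqrt n$. The hitting bound also holds in higher dimensions.

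## 2. Two tools

The process $Y$ is a lazy simple random walk, independent of $\omega$, and $X$ moves exactly when $Y$ holds. Call $(\omega((x,y),\cdot))_x$ the *layer* at $y$. The layers are independent, and each is stationary in $x$. This gives:

**Cut property.** On the event $Y[0,n]\cap Y[n+1,T]=\emptyset$, condition on $Y$, on $X_0,\dots,X_n$, and on all layers outside $Y[n+1,T]$. The conditional law of $(X_t-X_n)_{n\le t\le T}$ depends only on $Y$.

Fix a unit vector $e\in\mathbb R^{d_0}$. Put $V_n=e\cdot X_n$ and $\sigma(T)^2=\operatorname{Var}V_T$.

**Lemma 1.** *If $m\ge2$, then $\sigma(T)\ge cT^{3/16}$.*

*Proof.* Consider the martingale $N_n=E[V_T\mid Y,X_0,\dots,X_n]$. Suppose $1\le n<T$, $Y_{n-1}=Y_n$ and $Y[0,n]\cap Y[n+1,T]=\emptyset$. By the cut property, $N_n-V_n$ is a function of $Y$. Ellipticity then gives $E[(N_n-N_{n-1})^2\mid Y]\ge c$.

Two independent planar simple random walks from neighbouring sites have disjoint ranges up to time $T$ with probability at least $cT^{-5/8}$ [13, 15]. Projecting $Y$ onto two coordinates shows that each $n$ has the above properties with probability at least $cT^{-5/8}$. Sum over $n$. ∎

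The second tool is the "read-$k$" concentration inequality [10].

**Lemma 2.** *Consider a family of independent variables. For $\gamma$ in a finite set, let $F_\gamma\in[0,1]$ depend only on the variables indexed by $R_\gamma$. Let $\pi$ be a probability measure with $\pi\{\gamma:i\in R_\gamma\}\le\delta$ for every $i$. Then $\Psi=\sum_\gamma\pi(\gamma)F_\gamma$ satisfies*

$$P(|\Psi-E\Psi|>\eta)\le2e^{-2\eta^2/\delta},\qquad \operatorname{Var}\Psi\le\delta/4 .$$

*Proof.* Finer's inequality [9] states that $E\prod G_\gamma^{w_\gamma}\le\prod(EG_\gamma)^{w_\gamma}$ if each $G_\gamma\ge0$ depends only on $R_\gamma$, the weights are nonnegative, and $\sum_{\gamma:i\in R_\gamma}w_\gamma\le1$ for all $i$. Take $w_\gamma=\pi(\gamma)/\delta$ and $G_\gamma=e^{\lambda\delta(F_\gamma-EF_\gamma)}$. Hoeffding's lemma gives $Ee^{\lambda(\Psi-E\Psi)}\le e^{\lambda^2\delta/8}$, which implies both claims. ∎

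## 3. A criterion for diffusivity

Put $\alpha=1/8$, fix $p\ge64$, and let

$$M_t^u=\max_{n\le t}|V_n-V_0-un| .$$

Call $(T,u,S)$ *admissible* if $|u|\le1$ and

$$1+\|M_t^u\|_p\le(t/T)^\alpha S\qquad(t=1,\dots,T).$$

In particular $S\ge T^\alpha$. To such a triple associate the path

$$W(t)=\left(\frac{V_{tT}-V_0-utT}{S},\ \frac{Y_{tT}-Y_0}{\sqrt{2qT}}\right).$$

Its first component is denoted $W_1$.

A *test functional* is a Lipschitz map $F:C([0,1],\mathbb R^{1+m})\to[0,1]$ that is nondecreasing in the first component of the path.

Countably many test functionals determine weak convergence. To see this, note that their linear span is an algebra. For nonincreasing Lipschitz cutoffs $\psi$, it contains the bump functions

$$\psi\big(\max(w_1-w_1^0)\big)\,\psi\big(\max(w_1^0-w_1)\big)\,\psi\big(\|w_\perp-w_\perp^0\|_\infty\big),$$

where $w_\perp$ denotes the last $m$ components. The indicator of any open set is an increasing limit of functions $1-\prod_{i\le n}(1-\phi_i)$, with the $\phi_i$ taken from a fixed countable family of bumps. The portmanteau theorem now applies.

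Consider two properties, each required uniformly over admissible triples as $T\to\infty$.

**(A)** There is $C$ such that for each integer $K\ge1$ there is $\Lambda$ for which, when $T$ is large,

$$E(M_{KT}^u)^p\le E(M_{KT}^u\wedge\Lambda S)^p+CK^{\alpha p}S^p .$$

**(B)** For every $s\ge0$ and every test functional $F$,

$$E_\omega^{Z_{\lfloor sT\rfloor}}F(W)-EF(W)\to0\quad\text{in probability.}$$

**Proposition 3.** *Assume (A) and (B) for every $p\ge64$. Then:*

1. *The limit $v=\lim EV_T/T$ exists, and $\sigma$ is regularly varying with index $1/2$.*
2. *For each $p\ge64$ there is $C_p$ such that $(T,v,C_p\sigma(T))$ is admissible for all $T$.*
3. *Let $W^T$ be the path $W$ with $u=v$ and $S=\sigma(T)$. Under $P$, it converges to standard Brownian motion.*

*Proof. Step 1: subsequential limits.* Put $v_T=EV_T/T$. Let $S(T)$ be the least $S$ for which $(T,v_T,S)$ is admissible, and use this triple to define $W$. Note that $\sigma(T)\le S(T)$. By (A), the supremum of $|W_1|$ on any compact interval is bounded in $L^p$.

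Apply (B) to cutoffs of the running maximum and minimum of $W_1$. The Markov property and admissibility give, for each $s\ge0$ and small $\varepsilon$,

$$\limsup_{T\to\infty}P\Big(\sup_{t\le\varepsilon}|W_1(s+t)-W_1(s)|>\eta\Big)\le C(\varepsilon^\alpha/\eta)^p .$$

Since $\alpha p>1$, summing over $s\in\varepsilon\mathbb Z$ in a compact interval proves tightness.

By (B) and the Markov property, in any limit the path $(W(s+t)-W(s))_{t\le1}$ is independent of the past and distributed as $(W(t))_{t\le1}$. A continuous process with stationary independent increments is a Brownian motion. Its drift vanishes because $EW(1)=0$. The symmetry $y\mapsto-y$ makes its first component uncorrelated with the others. So every limit is $(aB_1,B_2,\dots,B_{m+1})$, where $B$ is standard and $a=\lim\sigma(T)/S(T)$ along the subsequence.

*Step 2: nondegeneracy.* By Step 1 and uniform integrability, for fixed $K$,

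$$\sigma(KT)=\sqrt K\,\sigma(T)+o(S(T)),\qquad T|v_{KT}-v_T|=o(S(T)).\tag{1}$$

Step 1 and (A) also give $\|M_{jT}^{v_T}\|_p\le C\sqrt j\,\sigma(T)+Cj^\alpha S(T)$ for $j\le K$ and large $T$. Use this bound for $(j-1)T<t\le jT$ with $j\ge2$, and use admissibility for $t\le T$. Changing the centering to $v_{KT}$ costs $(t/T)\,o(S(T))$. Hence, for large $T$,

$$S(KT)\le C_0\sqrt K\,\sigma(T)+C_0K^\alpha S(T),\tag{2}$$

with $C_0$ independent of $K$.

Choose $K$ so large that $\rho:=K^{\alpha-1/2}\le1/(4C_0)$ and $2C_0K^\alpha<K^{3/16}$. If $\sigma(T)<\rho S(T)$, then (2) gives $S(KT)\le2C_0K^\alpha S(T)$. By Lemma 1, this cannot hold for all large $T=K^n$.

If instead $\sigma(T)\ge\rho S(T)$ and $T$ is large, then (1) and (2) give

$$\frac{\sigma(KT)}{S(KT)}\ge\frac{\sqrt K\sigma(T)/2}{2C_0\sqrt K\sigma(T)}\ge\rho .$$

Therefore $\sigma(K^n)\ge\rho S(K^n)$ for all large $n$.

*Step 3: all scales.* Along $T=K^n$, the path centered by $v_T$ and normalized by $\sigma(T)$ now converges to standard Brownian motion, with suprema bounded in $L^p$. Thus $\sigma(\lfloor sK^n\rfloor)/\sigma(K^n)\to\sqrt s$ locally uniformly in $s>0$. This proves regular variation.

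Summing the second relation in (1) shows that $v_{K^n}$ has a limit $v$, and that $|v-v_{K^n}|=o(\sigma(K^n)/K^n)$. All remaining assertions follow by comparing $T$ with the next power of $K$. ∎

Given these conclusions, put

$$\xi=\frac{V_T-vT}{\sigma(T)},\qquad \zeta=\frac{V_{2T}-2vT}{\sigma(T)},$$

and let $\xi'$ be an independent copy of $\xi$. Let $\mathcal F$ be the class of nondecreasing $1$-Lipschitz functions $\mathbb R\to[0,1]$. The last property is:

**(C)** For some $c>0$, all large dyadic $T$ and all $f\in\mathcal F$,

$$|Ef(\zeta)-Ef(\xi+\xi')|\le\varepsilon_T:=e^{-c(\log T)^{1/4}} .$$

**Proposition 4.** *If (C) also holds, then $\sigma(T)^2/T$ has a limit in $(0,\infty)$.*

*Proof.* Let $\Lambda\ge1$ and let $\chi(s)$ be $s$ truncated to $[-\Lambda,\Lambda]$. Both $\chi$ and $\chi^2$ are linear combinations of a constant and two members of $\mathcal F$, with coefficients $O(\Lambda^2)$. The fourth moments of $\xi$ and $\zeta$ are bounded. Hence

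$$\operatorname{Var}\zeta=2+O(\Lambda^2\varepsilon_T+\Lambda^{-2}).$$

Taking $\Lambda=\varepsilon_T^{-1/4}$ gives $\sigma(2T)^2/(2\sigma(T)^2)=1+O(\sqrt{\varepsilon_T})$. These errors are summable over dyadic $T$, so $\sigma(2^j)^2/2^j$ has a positive finite limit. Regular variation extends the limit to all $T$. ∎

## 4. Three or more free coordinates

In this section $m\ge3$.

**Lemma 5.** *Let $\mathcal C$ be the event that, for some $n\le T^{1/20}$, the set $Y[n+1,\infty)$ is disjoint from $Y[0,n]\cup\{|y|\le T^{1/100}\}$. For large $T$, $P(\mathcal C^c)\le e^{-c\sqrt{\log T}}$.*

*Proof.* Project $Y$ onto three coordinates and delete the holding steps. This gives a simple random walk $\Gamma$ in $\mathbb Z^3$. Call $j$ a *cut time* if $\Gamma[0,j]\cap\Gamma[j+1,\infty)=\emptyset$.

Lawler [13, Theorems 1.1 and 1.2] proved that there is $c_1>0$ such that, for large $n$, with probability at least $c_1$ some $j\in[c_1n,(1-c_1)n]$ satisfies $\Gamma[0,j]\cap\Gamma[j+1,n]=\emptyset$.

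A planar Brownian path has zero area. So, by Donsker's theorem, for small $\varepsilon$ and large $n$ the following both hold with probability at least $1-c_1/2$:

- $\Gamma[0,n]$ lies in the ball of radius $\sqrt n/\varepsilon$;
- the line $\Gamma_n+\mathbb Re_1$ is at distance at least $\varepsilon\sqrt n$ from $\Gamma[0,(1-c_1)n]$.

Given such a path, with probability at least $c(\varepsilon)$ the walk follows this line far outside the ball and never returns to the ball. Hence $[c_1n,n]$ contains a cut time with probability at least $c$.

Put $A=\lceil e^{\sqrt{\log T}}\rceil$ and $n_i=A^{3i}$. The number of intervals $[n_i/A,An_i]$ contained in $[T^{0.03},T^{0.04}]$ is of order $\sqrt{\log T}$. For each of them, consider the event that some $j\in[c_1n_i,n_i]$ satisfies

$$\Gamma[n_i/A,j]\cap\Gamma[j+1,An_i]=\emptyset .$$

These events are independent and have probability at least $c$. So one of them occurs, outside probability $e^{-c\sqrt{\log T}}$.

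Such a $j$ is a cut time unless $\Gamma[0,n_i/A]$ meets $\Gamma[c_1n_i,\infty)$, or $\Gamma[0,n_i]$ meets $\Gamma[An_i,\infty)$. Each of these has probability at most $CA^{-1/4}$. Indeed, $\Gamma[0,n]$ leaves the ball of radius $A^{1/4}\sqrt n$ with probability $O(A^{-1/2})$, and $\Gamma$ visits that ball after time $c_1An$ with probability $O(A^{-1/4})$.

Finally, outside probability $O(T^{-c})$, the walk $\Gamma$ avoids the ball of radius $T^{0.01}$ after time $T^{0.03}$, and its first $T^{0.04}$ steps take at most $T^{1/20}$ steps of $Y$. ∎

**Lemma 6.** *Let $G\in[0,1]$ be a function of $(Z_n-Z_0)_{n\le T}$ that is $T^{-1/10}$-Lipschitz in the $X$-part, for the supremum norm. For large $T$, uniformly in $G$ and $z$,*

$$P\big(|E_\omega^zG-EG|>e^{-c\sqrt{\log T}}\big)\le e^{-T^c}.$$

*Proof.* Take $z=0$ and $r=T^{1/100}$. Let $\mathcal N$ be generated by the layers with $|y|\le r$. Each other layer is visited by $Y$ with probability at most $C/r$. Apply Lemma 2 conditionally on $\mathcal N$, with $\gamma$ ranging over the paths of $Y$ up to time $T$. This gives

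$$|E_\omega^0G-E[G\mid\mathcal N]|\le r^{-1/4}$$

outside probability $2e^{-c\sqrt r}$.

On $\mathcal C$, let $n$ be the first time as in Lemma 5. Let $G'$ be $G$ evaluated with $X_t$ replaced by $X_{t\vee n}-X_n$. Then $|G-G'|\le T^{-1/20}$. By the cut property, $E[G'1_{\mathcal C}\mid\mathcal N]$ is deterministic. So $E[G\mid\mathcal N]$, and hence $EG$, lies within $T^{-1/20}+P(\mathcal C^c)$ of this constant. ∎

**Proof of the theorem in case (I).** Lemma 6 permits a union bound over polynomially many starting points. Since $S\ge T^{1/8}$, it gives (B).

For (A), take a Lipschitz $G$ that equals $0$ when $M_T^u\le3S$ and $1$ when $M_T^u\ge4S$. Outside probability $T^{-p-1}$, we get $P_\omega^z(M_T^u>4S)\le1/2$ for all $|z|\le KT$.

Cut the path into pieces, each ending after $T$ steps or as soon as its centered displacement exceeds $4S$. Each piece has centered displacement at most $6S$. Each piece begun before time $KT$ lasts $T$ steps with conditional probability at least $1/2$. Thus

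$$P_\omega^0(M_{KT}^u>6jS)\le P(\operatorname{Bin}(j,1/2)<K).$$

In the exceptional environments, use $M_{KT}^u\le2KT$. This proves (A).

For (C), apply Lemma 6 at each possible value $(x,y)$ of $Z_T$, with

$$G=f\big((e\cdot x+V_T-V_0-2vT)/\sigma(T)\big),$$

and use the Markov property.

Propositions 3 and 4 now apply in every direction $e$. So $v=\lim EX_T/T$ and $\Sigma=\lim\operatorname{Cov}(X_T)/T$ exist, and $\Sigma$ is positive definite. The full diffusively rescaled path is tight, with uniformly integrable squares.

Lemma 6 applies to all bounded Lipschitz functionals of this path. As in Step 1 of Proposition 3, every annealed limit is therefore a Brownian motion, and its covariance is $\Sigma\oplus2qI_m$. Lemma 6 and Borel–Cantelli, applied to a countable determining family, give quenched convergence on $[0,1]$. Scaling extends it to every compact interval. The walk is transient because $Y$ is. ∎

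## 5. Dimension three: duality and Gaussian limits

From now on $m=2$, $d_0=1$ and $V=X$. Write

$$\omega(z,\pm e_1)=(1-4q)\big(\tfrac12\pm b(z)\big),$$

and let $\omega^*$ be the environment with $b$ replaced by $-b$.

### 5.1 Duality and the monotone flow

The next identity is the time-dependent form of Conlon's duality. It is an instance of Siegmund duality [18].

**Lemma 7.** *If $x+a+|y-y'|_1+n$ is odd, then*

$$P_\omega^{(x,y)}(X_n>a,\ Y_n=y')=P_{\omega^*}^{(a,y')}(X_n<x,\ Y_n=y).$$

*Proof.* Take $x\equiv a\pmod2$ in one layer $y$. Let $x'$ be the result of an axial step from $x$ in $\omega$, and $a'$ the result of an axial step from $a$ in $\omega^*$. The events $x'>a$ and $x>a'$ have the same probability. It equals $0$, $\frac12+b(a,y)$ or $1$, according as $x<a$, $x=a$ or $x>a$.

Condition on the path of $Y$, and apply this identity to each axial step, beginning with the last. Then sum over paths, using that a path of $Y$ and its reversal are equally likely. ∎

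We also use the corresponding monotone coupling, as in [3, 11]. Take i.i.d. uniform variables $U_n$. When $Y$ holds at time $n$, a walker at $(x,Y_n)$ moves right if $U_n\le\frac12+b(x,Y_n)$, and left otherwise. Let $\Phi_{s,t}(x)$ be the axial position at time $t$ of the walker that is at $(x,Y_s)$ at time $s$. The construction has three properties.

- **(F1)** $\Phi_{s,t}(x)\le\Phi_{s,t}(x+2)$.
- **(F2)** Given $Y$, the field $(\Phi_{s,n}(x)-x)_{x\in\mathbb Z,\,s\le n\le t}$ is stationary in $x$. Its law depends only on the increments of $Y$ in $[s,t]$.
- **(F3)** Given $Y$, this field depends only on $U_s,\dots,U_{t-1}$ and the layers in $Y[s,t]$.

For even $\ell$, the *$\ell$-grid* consists of the integers congruent to $0$ or $1$ modulo $\ell$. Every integer lies between two grid points of its own parity, each within distance $\ell$.

Put $D_{s,t}(x)=\max_{s\le n\le t}|\Phi_{s,n}(x)-x-u(n-s)|$. Let $I$ be an interval and $\lambda\ge4$. Using (F1), (F2) and an $\ell$-grid with $\lambda/4\le\ell\le\lambda/2$, we get

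$$P\Big(\max_{x\in I}D_{s,s+t}(x)>\lambda\Big)\le C(1+|I|/\lambda)\,P(M_t^u>\lambda/2).\tag{3}$$

### 5.2 Tails

**Lemma 8.** *Property (A) holds.*

*Proof.* Put $\varphi(\lambda)=P(M_T^u>\lambda)$ and $N=\lceil K^{\alpha/2}\rceil$, and take $\lambda\ge8K$. Divide $[0,KT]$ into $K$ blocks of length $T$. For $0\le j<K$, let

$$D_j=\max_{|x-ujT|\le\lambda}D_{jT,(j+1)T}(x).$$

If $M_{KT}^u>\lambda$, then $\sum_jD_j>\lambda$, as one sees by stopping at the first crossing of $\lambda$.

Call block $j$ *active* if $D_j>\lambda/(2K)$. By (3), this has probability at most $CK\varphi(\lambda/4K)$. If $\sum_jD_j>\lambda$, one of the following occurs:

1. Some $D_j$ exceeds $\lambda/(2N)$.
2. Two active blocks have disjoint $Y$-ranges.
3. Some active block is followed by $N$ blocks, not necessarily consecutive, whose $Y$-ranges intersect pairwise.

By (3), the first event has probability at most $CKN\varphi(\lambda/4N)$.

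For the second, blocks with disjoint ranges are conditionally independent given $Y$, by (F3). By (F2), their conditional probabilities of being active are independent functions of $Y$. So its probability is at most $CK^4\varphi(\lambda/4K)^2$.

In the third event, the condition on the later blocks is independent of the activity of the given block, by (F2). We claim that this condition has probability at most $CK^{-p-2}$.

Put $R=1+\log K$. Outside probability $CKe^{-cR^2}$, all block ranges have diameter at most $R\sqrt T$. The condition then forces the sequence $(Y_{jT})_{j<K}$ to make $N$ visits to the ball of radius $2R\sqrt T$ around one of its points, starting from that point. From any starting point, the expected number of visits to such a ball is at most $1+\sum_{j\le K}CR^2/j\le CR^3$. Iterating Markov's inequality with the Markov property bounds the total probability by $CKe^{-cN/R^3}$. This proves the claim.

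Altogether,

$$P(M_{KT}^u>\lambda)\le CKN\varphi(\lambda/4N)+CK^{-p}\varphi(\lambda/4K)+CK^4\varphi(\lambda/4K)^2 .$$

Multiply by $p\lambda^{p-1}$ and integrate over $\lambda\ge\Lambda S$, where $\Lambda\ge8K$. Since $\|M_T^u\|_p\le S$, the result is at most

$$C\big(KN^{p+1}+1+K^{2p+4}\Lambda^{-p}\big)S^p .$$

For large $\Lambda$, this is at most $CK^{\alpha p}S^p$. ∎

### 5.3 Self-averaging

**Lemma 9.** *Put $L=e^{(\log T)^{1/3}}$. For each test functional $F$ and each $\eta>0$, uniformly over admissible triples,*

$$P\Big(\max_{|x|\le S,\ |y|_\infty\le\sqrt T}\big|E_\omega^{(x,y)}F(W)-EF(W)\big|>\eta\Big)\le\frac{C(F,\eta)}L .$$

*Proof.* Assume $T$ is large. Let $g\in[T/L,2T/L)$ be dyadic, and let $z=(x,y)$ range over the stated box.

*Step 1: times before $g$.* For $t=1,2,4,\dots,g/2$, put $\lambda_t=4(t/T)^{\alpha/2}S\ge4$. Let $\ell=2+\sum_t\lambda_t$. Then $\ell$ is comparable to $SL^{-\alpha/2}$, and in particular $\ell\le S$.

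Let $\pi_t(y')$ be the quenched probability, given $Y_t=y'$, that $D_{t,2t}(x')>\lambda_t$ for some $x'$ with $|x'-ut|\le2S$. By (3) and admissibility,

$$E\pi_t(y')\le C(t/T)^{\alpha(p-1)/2}\le C(t/T)^3 .$$

If $M_g^u>\ell$, there is a first $t$ with $D_{t,2t}(X_t)>\lambda_t$. At that time $|X_t-ut|\le2S$. Therefore

$$\max_zP_\omega^z(M_g^u>\ell)\le\sum_t\frac{Ct}T+\sum_t\frac Ct\sum_{|y'|_\infty\le2\sqrt T}\pi_t(y').$$

The first sum is $O(L^{-1})$, and the second has expectation $O(L^{-2})$. So, outside probability $C/L$,

$$\max_zP_\omega^z(M_g^u>\ell)\le C/L.\tag{4}$$

*Step 2: times after $g$.* It suffices to treat the sites $z$ with $|z|_1$ of one given parity. The parity of $X_g$ is then a function of $Y_g$. For an integer $a$, let $a'\in\{a,a+1\}$ have that parity.

Let $\widetilde W^a$ vanish up to time $g/T$. Afterwards, let it be the centered, rescaled increment since time $g$ of $(\Phi_{g,n}(a'),Y_n)$. Let $\Psi(a,y)$ be the quenched mean of $F(\widetilde W^a)$ when $Y_0=y$. By (F2), $\mu=E\Psi(a,y)$ does not depend on $a$ or $y$.

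Given $Y$, only the layers in $Y[g,T]$ are used. The strong Markov property gives, for every $y'$,

$$P(y'\in Y[g,T])\le\frac{\sum_{n=g}^{2T}C/n}{\sum_{n\le T}P(Y_n=0)}\le C(\log T)^{-2/3}.$$

By Lemma 2,

$$P(|\Psi(a,y)-\mu|>\eta)\le2e^{-c\eta^2(\log T)^{2/3}}.$$

Apply this to the multiples $a$ of $\lceil\ell\rceil$ within $5S$ of $ug$, and to $y$ in a net of spacing $\lfloor\sqrt T/L\rfloor$. There are at most $CL^3$ such pairs. Also $|\Psi(a,y)-\Psi(a,y')|\le C|y-y'|/\sqrt g$, because $\Psi$ depends on $y$ only through the law of $Y_g$. Hence, outside probability $C/L$, we have $|\Psi(a,y)-\mu|\le2\eta$ for all these $a$ and all $|y|_\infty\le\sqrt T$.

*Step 3: comparison.* Given $z$, choose one of these $a$ with $\ell\le a-x-ug\le3\ell$. On $\{M_g^u\le\ell\}$, property (F1) gives $W_1\le\widetilde W_1^a+4\ell/S$ throughout $[0,1]$. The other components of the two paths differ by $O(L^{-1/2})$ in expected supremum norm. With (4), this yields

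$$E_\omega^zF(W)\le\Psi(a,y)+o(1)$$

uniformly in $z$. Choosing $a$ on the other side gives the matching lower bound.

So $\max_z|E_\omega^zF(W)-\mu|\le3\eta$ outside probability $C/L$. Taking expectations gives $|EF(W)-\mu|\le4\eta$. Replace $\eta$ by $\eta/7$. ∎

By (A), with probability arbitrarily close to one, $Z_{\lfloor sT\rfloor}$ lies in a bounded number of deterministic translates of the box in Lemma 9. So (B) holds, and Proposition 3 applies. In particular, $\sigma(T)=T^{1/2+o(1)}$.

Put

$$B(z,t)=z+\{(x,y):|x|\le\sigma(t),\ |y|_\infty\le\sqrt t\}.$$

Given $\eta>0$, call $z$ *$t$-good* if the law of $W^t|_{[0,1]}$ under $P_\omega^z$ is at Prokhorov distance less than $\eta$ from Wiener measure. Since countably many test functionals determine convergence, sufficiently close agreement on finitely many of them implies this. Lemma 9 and Proposition 3 therefore give

$$P\big(\text{some point of }B(z,t)\text{ is not }t\text{-good}\big)\le C_\eta e^{-(\log t)^{1/3}}.\tag{5}$$

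## 6. Dimension three: the scale is diffusive

So far we have used only that the layers are i.i.d. and stationary. This cannot suffice for $m=2$: constant layers give a planar random walk in random scenery, whose scale is $\sqrt{T\log T}$ [4]. We now use independence along the axis.

**Proposition 10.** *For some $c>0$, all large dyadic $T$ and all $f\in\mathcal F$,*

$$\operatorname{Var}\big(E_\omega^0f(\xi)\big)\le e^{-c(\log T)^{1/4}} .$$

### 6.1 Proof when $v\ne0$

Put $g=\lfloor T^{3/4}\rfloor$ and $\ell=T^{2/5}$. Choose integers $x^\pm$, as functions of $Y$, with the parity of $X_g$ and with $\ell\le\pm(x^\pm-vg)\le\ell+2$. Define

$$F^\pm=f\Big(\frac{\Phi_{g,T}(x^\pm)-vT}{\sigma(T)}\Big)\,1\big\{|\Phi_{g,n}(x^\pm)-vn|\le T^{2/3}\text{ for }g\le n\le T\big\}.$$

By the moment bounds of Proposition 3, outside probability $O(1/T)$ both indicators equal one and $x^-\le X_g\le x^+$. Then $F^-\le f(\xi)\le F^+$.

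By (F1) and (F2), the difference $\Phi_{g,T}(x^+)-\Phi_{g,T}(x^-)$ is nonnegative with mean at most $2\ell+4$. Hence $E(f(\xi)-F^+)^2\le CT^{-1/11}$.

Given $Y$, the variable $F^+$ uses only the sites $(x,Y_n)$ with $g\le n\le T$ and $|x-vn|\le T^{2/3}$. Since $v\ne0$, a given site is among these with probability at most $CT^{2/3}/g$. Lemma 2, applied to individual sites, gives $\operatorname{Var}E[F^+\mid\omega]\le CT^{-1/12}$. The two bounds prove the proposition in this case. ∎

### 6.2 Regularity of monotone functions when $v=0$

Call $h(z,n)$ *caloric* for $\omega$ on a time interval if $h(z,n)=E_\omega^zh(Z_1,n+1)$ for all $z$, whenever $n$ and $n+1$ lie in that interval. Call it *monotone* if $h(z+2e_1,n)\ge h(z,n)$.

Fix either parity of $|z|_1+n$. Let $Q(z,n,r)$ be the set of points of $B(z,r)\times[n,n+r]$ with that parity. Put $\theta=2/5$.

**Lemma 11.** *There is a dyadic $R$ such that the following holds for all small $\eta$ and all large dyadic $r$. Suppose every point of $B(z,r)$ is $R^8r$-good. If $h$ is monotone and caloric on $[n,n+R^9r]$, then*

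$$\operatorname{osc}_{Q(z,n,r)}h\le R^{-9\theta}\operatorname{osc}_{Q(z,n,R^9r)}h .$$

*Proof.* Translate so that $(z,n)=(0,0)$, and put $t=R^8r$. Start walks $Z^1,Z^2$ at two points $(z_i,n_i)\in Q(0,0,r)$. Measure space in the units of $W^t$, and time in units of $t$. By regular variation, the starting points are $O(R^{-4})$. The starting times are at most $R^{-8}$. Constants in this proof do not depend on $R$.

By Strassen's theorem, each walk can be coupled with a Brownian motion $\beta^i$ from the same space-time point, so that the two stay within $\eta$ up to time $1$, outside probability $\eta$.

Choose $\varepsilon\le1/4$, a negative power of two, so small that Brownian motion moves by more than $R^{-4}/4$ in time $\varepsilon$ with probability at most $R^{-4}$.

The Gaussian laws of $\beta^1(1-\varepsilon)+R^{-4}e_1$ and $\beta^2(1-\varepsilon)$ have total variation distance $O(R^{-4})$. Gluing these couplings, we can couple the walks up to time $1-\varepsilon$ so that at that time

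$$X^2-X^1\ge R^{-4}-2\eta,\qquad|Y^2-Y^1|\le2\eta,$$

outside probability $CR^{-4}+2\eta$.

In the remaining time, couple the $Y$-components so that their endpoints agree outside conditional probability $C\eta/\sqrt\varepsilon$. Generate each $X$-component from its conditional law given its $Y$-path. Each walk retains its own law. So each $X^i$ moves by at most $R^{-4}/4+2\eta$ in this last interval, outside probability $R^{-4}+\eta$.

The box $B(0,R^9r)$ has rescaled half-widths at least $c\sqrt R$. Each walk therefore reaches its inner boundary by time $1$ with probability at most $CR^{-4}+\eta$.

Take $\eta$ small in terms of $R$ and $\varepsilon$. Outside probability $CR^{-4}$, neither walk reaches this boundary, and at time $t$ we have $Y^1=Y^2$ and $X^1\le X^2$. The lattice positions $X^1,X^2$ then have the same parity, so $h(Z^1_t,t)\le h(Z^2_t,t)$. Optional stopping gives

$$h(z_1,n_1)-h(z_2,n_2)\le CR^{-4}\operatorname{osc}_{Q(0,0,R^9r)}h .$$

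Since $9\theta<4$, a large $R$ proves the lemma. ∎

Fix this $R$. Fix $\eta$ small enough for Lemma 11, and also so that

$$P_\omega^z\Big(\sup_{s\le1}|W^t(s)|\le\tfrac14\Big)\ge c\qquad\text{whenever }z\text{ is }t\text{-good}.\tag{6}$$

For dyadic $T$, let $k$ be the largest dyadic number not exceeding $e^{(\log T)^{1/4}}$. Put $r=T/k$ and

$$\Omega_j=\{(x,y):|x|\le jk\sigma(T),\ |y|_\infty\le jk\sqrt T\}.$$

Let $\mathcal G_T$ be the event that every point of $\Omega_3$ is $t$-good for every dyadic $t\in[r,T]$, in both $\omega$ and $\omega^*$.

The reflection of $\omega^*$ in $x=0$ has the law of $\omega$. So (5) holds for $\omega^*$ with the same $\sigma$. By regular variation, $\Omega_3$ is covered by $k^C$ boxes at each of these scales. Thus

$$P(\mathcal G_T^c)=O(k^{-A})\qquad\text{for every }A.\tag{7}$$

On $\mathcal G_T$ we can iterate Lemma 11. Let $z\in\Omega_2$ and $r\le\rho\le t\le T$, with $\rho$ dyadic. Let $h$ be monotone, and caloric on $[n,n+t]$ for $\omega$ or for $\omega^*$. Then

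$$\operatorname{osc}_{Q(z,n,\rho)}h\le C(\rho/t)^\theta\sup_{\mathbb Z^3\times[n,n+t]}|h|.\tag{8}$$

Duality turns this regularity for $\omega^*$ into a bound on transition probabilities for $\omega$.

**Lemma 12.** *On $\mathcal G_T$, for $z\in\Omega_2$ and $n\le2T$,*

$$P_\omega^0(Z_n\in B(z,r))\le C\Big(\frac r{n+r}\Big)^{1+\theta}.$$

*Proof.* We may assume $n\ge4r$. For $0\le j\le n/2$, put

$$h^*(z',j)=P_{\omega^*}^{z'}(X_{n-j}<0,\ Y_{n-j}=0).$$

This function is caloric for $\omega^*$ and bounded by $C/n$. By (F1), $-h^*$ is monotone.

Fix a layer $y'$ that meets $B(z,r)$. Choose $a<a'$ just outside the two axial ends of the box, with the parity required by Lemma 7. Both $(a,y')$ and $(a',y')$ lie in $B(z,2r)$. Lemma 7 and (8) give

$$P_\omega^0(a<X_n<a',\ Y_n=y')=h^*((a,y'),0)-h^*((a',y'),0)\le\frac Cn\Big(\frac rn\Big)^\theta .$$

Sum over the $O(r)$ choices of $y'$. ∎

### 6.3 Proof of Proposition 10 when $v=0$

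Put $H(\omega)=E_\omega^0f(X_T/\sigma(T))$. Tile $\mathbb Z^3$ by boxes of size $\lfloor\sigma(r)/2\rfloor\times\lfloor\sqrt r/2\rfloor\times\lfloor\sqrt r/2\rfloor$. Let $B_i$ be the tiles that meet $\Omega_1$; there are at most $k^C$ of them. Choose $z_i\in B_i$ and put $B_i^+=B(z_i,r)$. These enlarged boxes have bounded overlap.

Let $\omega^i$ be $\omega$ with the sites in $B_i$ resampled. Treat all sites outside $\bigcup_iB_i$ as one further block. Resampling that block changes $H$ by at most the quenched probability of leaving $\Omega_1$ by time $T$, whose mean is $O(k^{-2})$. The Efron–Stein inequality gives

$$\operatorname{Var}H\le\sum_iE\big(H(\omega)-H(\omega^i)\big)^2+Ck^{-2}.\tag{9}$$

Suppose that both $\omega$ and $\omega^i$ belong to $\mathcal G_T$. The function

$$h(z,n)=E_{\omega^i}^zf(X_{T-n}/\sigma(T))$$

is monotone, caloric for $\omega^i$, and takes values in $[0,1]$. Moreover,

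$$H(\omega)-H(\omega^i)=E_\omega^0\big[h(Z_T,T)-h(Z_0,0)\big].$$

Define excursions as follows. Let $\tau_1$ be the first time in $B_i$. Let $\tau_j'$ be the minimum of $\tau_j+r$, of $T$, and of the first time after $\tau_j$ on the inner boundary of $B_i^+$. Let $\tau_{j+1}$ be the first time $\ge\tau_j'$ in $B_i$. Keep only those $j$ with $\tau_j<T$.

Outside the excursions, the walk is not in $B_i$, so the increments of $h(Z_n,n)$ have conditional mean zero. Put

$$w(n)=\Big(\frac r{T+2r-n}\Big)^\theta,\qquad0\le n<T+r.$$

During excursion $j$, the value of $h$ changes by at most $Cw(\tau_j)$. This follows from (8) when $T-\tau_j\ge r$, and from $0\le h\le1$ otherwise.

By (6), with conditional probability at least $c$, the walk stays in the interior of $B_i^+$ throughout $[\tau_j,\tau_j+r]$. The intervals $[\tau_j,\tau_j+r)$ for which this happens are disjoint. Since $w$ is increasing,

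$$|H(\omega)-H(\omega^i)|\le CE_\omega^0\sum_jw(\tau_j)\le\frac Cr\sum_{n<T+r}w(n)P_\omega^0(Z_n\in B_i^+)=:I_i .$$

Expand $\sum_iI_i^2$ as a sum over pairs of times $n\le n'$. At the later time, use Lemma 12. At the earlier time, use $\sum_iP_\omega^0(Z_n\in B_i^+)\le C$ and $w(n)\le w(n')$. On $\mathcal G_T$ this gives

$$\begin{aligned}
\sum_iI_i^2&\le\frac C{r^2}\sum_{n'<T+r}(n'+1)\,w(n')^2\Big(\frac r{n'+r}\Big)^{1+\theta}\\
&\le C\int_0^{k+1}(k+2-s)^{-2\theta}(s+1)^{-\theta}\,ds\\
&\le Ck^{1-3\theta}=Ck^{-1/5}.
\end{aligned}$$

By (7), the cases in which $\omega$ or $\omega^i$ lies outside $\mathcal G_T$ contribute $O(k^{-1})$ to (9). Hence $\operatorname{Var}H\le Ck^{-1/5}$. ∎

### 6.4 Proof of the theorem in case (II)

We first verify (C). Let $\delta$ be the bound in Proposition 10, and put $L=\delta^{-1/6}$. For $f\in\mathcal F$, define

$$J(x,y)=E_\omega^{(x,y)}f\Big(\frac{X_T-2vT}{\sigma(T)}\Big),\qquad\bar J(x)=EJ(x,y).$$

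Then $Ef(\zeta)=EJ(X_T,Y_T)$ and $Ef(\xi+\xi')=E\bar J(X_T)$. The function $J$ is nondecreasing in $x$ on each parity class, and $\bar J$ is $1/\sigma(T)$-Lipschitz. Proposition 10, applied to a translate of $f$, gives $\|J(x,y)-\bar J(x)\|_2\le\sqrt\delta$.

Use a grid of spacing comparable to $\sigma(T)/L$. For each $y$,

$$E\max_{|x-vT|\le L\sigma(T)}|J(x,y)-\bar J(x)|\le C/L+CL^2\sqrt\delta\le C/L .$$

Since $Y_T$ is independent of $\omega$ and $P(|\xi|>L)\le C/L^2$, property (C) follows. Proposition 4 gives $\sigma(T)^2/T\to\Sigma\in(0,\infty)$.

The bound (5) is summable over dyadic $t$, for every $\eta>0$. By Borel–Cantelli, for almost every $\omega$ the quenched law of $W^T|_{[0,1]}$ converges to Wiener measure along dyadic $T$. For general $n$ and a time horizon $t_0$, choose a dyadic $T\in[nt_0,2nt_0)$ and use Brownian scaling. This proves the invariance principle.

It remains to prove transience. If $v\ne0$, the moment bounds of Proposition 3 and Borel–Cantelli give $X_n/n\to v$ almost surely. If $v=0$, then (6) and Lemma 12 give, on $\mathcal G_T$,

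$$P_\omega^0\big(Z_n=0\text{ for some }n\in[T/2,T]\big)\le\frac Cr\sum_{T/2\le n<T+r}P_\omega^0(Z_n\in B(0,r))\le Ck^{-\theta}.$$

Both $k^{-\theta}$ and $P(\mathcal G_T^c)$ are summable over dyadic $T$. So the origin is almost surely visited only finitely often. ∎

## References

1. E. Baur, An invariance principle for a class of non-ballistic random walks in random environment, *Probab. Theory Related Fields* 166 (2016).
2. N. Berger, O. Zeitouni, A quenched invariance principle for certain ballistic random walks in i.i.d. environments, arXiv:math/0702306.
3. O. Blondel, M. Hilário, A. Teixeira, Random walks on dynamical random environments with non-uniform mixing, *Ann. Probab.* 48 (2020).
4. E. Bolthausen, A central limit theorem for two-dimensional random walks in random sceneries, *Ann. Probab.* 17 (1989).
5. E. Bolthausen, A.-S. Sznitman, O. Zeitouni, Cut points and diffusive random walks in random environment, *Ann. Inst. H. Poincaré Probab. Statist.* 39 (2003), 527–555.
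6. J. Bricmont, A. Kupiainen, Random walks in asymmetric random environments, *Comm. Math. Phys.* 142 (1991).
7. J. G. Conlon, On homogenization of a diffusion perturbed by a periodic reflection invariant vector field, arXiv preprint (2006).
8. I. del Tenno, Cut points and diffusions in random environment, arXiv:0805.0886.
9. H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992).
10. D. Gavinsky, S. Lovett, M. Saks, S. Srinivasan, A tail bound for read-$k$ families of functions, *Random Structures Algorithms* 47 (2015).
11. M. Holmes, R. Sun, A monotonicity property for random walk in a partially random environment, arXiv:1005.0927.
12. G. Lawler, Weak convergence of a random walk in a random environment, *Comm. Math. Phys.* 87 (1982).
13. G. Lawler, Cut times for simple random walk, *Electron. J. Probab.* 1 (1996), no. 13.
14. G. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
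15. G. Lawler, O. Schramm, W. Werner, Values of Brownian intersection exponents II: plane exponents, *Acta Math.* 187 (2001).
16. OpenAI, *A directional zero–one law under strict ellipticity* and *Directional transience implies ballisticity*, preprints (2026), github.com/openai/math.
17. F. Rassoul-Agha, T. Seppäläinen, Almost sure functional central limit theorem for ballistic random walk in random environment, arXiv:0705.4116.
18. D. Siegmund, The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes, *Ann. Probab.* 4 (1976).
19. Ya. G. Sinai, The limiting behavior of a one-dimensional random walk in a random medium, *Theory Probab. Appl.* 27 (1982).
20. A.-S. Sznitman, Slowdown estimates and central limit theorem for random walks in random environment, *J. Eur. Math. Soc.* 2 (2000).
21. A.-S. Sznitman, O. Zeitouni, An invariance principle for isotropic diffusions in random environment, *Invent. Math.* 164 (2006).
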